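# Universality of the connected components of Hilbert schemes of smooth curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{Sm}^p$ be the open part of the Hilbert scheme of $\mathbb P^r_{\mathbb C}$ formed by the smooth connected nondegenerate curves with Hilbert polynomial $p$. We prove that every point of every scheme of finite type defined over $\overline{\mathbb Q}$ has a Zariski neighbourhood which is the quotient of a connected component of some $\mathrm{Sm}^p$ by the projective group. Nilpotents are preserved and no free parameters are added. Thus these quotients realize every singularity and every birational type defined over $\overline{\mathbb Q}$. The curves lie on Kummer varieties, and the equations of the given scheme are encoded in a polarization.

## 1 Introduction

Let $\mathrm{Hilb}^p$ denote the Hilbert scheme of closed subschemes of $\mathbb P^r=\mathbb P^r_{\mathbb C}$ with Hilbert polynomial $p$, and let $\mathrm{PGl}:=\operatorname{Aut}\mathbb P^r$. By a theorem of R. Hartshorne [H], $\mathrm{Hilb}^p$ is connected. For a point $Y\in\mathrm{Hilb}^p$ with Hilbert function $h_Y$ set
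$$H^{\geq}(Y):=\{Y'\in \mathrm{Hilb}^p\mid h_{Y'}=h_Y,\ h^i(\mathcal O_{Y'}(j))\geq h^i(\mathcal O_Y(j))\ \forall\, i,j\},$$
and define $H^{=}(Y)$ by asking for equality throughout. Extending work of G. Gotzmann, K. Pardue and D. Mall, S. Fumasoli [F] showed in 2005 that $H^{\geq}(Y)$ is connected as well.

The connecting deformations in these theorems pass through monomial ideals. They give no information on the open subscheme
$$\mathrm{Sm}^p\subset \mathrm{Hilb}^p$$
of smooth connected nondegenerate curves. To classify projective curves is to describe the components of $\mathrm{Sm}^p$ modulo $\mathrm{PGl}$, and one would like to know which schemes arise in this way.

D. Mumford [Mu] found a non-reduced component in 1962. B. Fantechi and R. Pardini [FP] found curves lying on arbitrarily many components in 1996. R. Vakil [V] proved in 2006 that every singularity of finite type over $\mathbb Z$ appears on a Hilbert scheme of smooth curves, up to smooth morphisms. In all these constructions the curves move in large linear systems on surfaces, so the singularity comes with many free parameters.

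Some parameters were expected to be unavoidable. A curve is called *rigid* if its orbit under $\mathrm{PGl}$ is open in $\mathrm{Hilb}^p$. According to a conjecture of J. Harris and I. Morrison [HM, 1.47], only rational normal curves are rigid. A stronger folklore conjecture says that no component of genus $g>0$ maps to a point of $M_g$. C. Keem, Y.-H. Kim and A. F. Lopez [KKL] proved both for $r=3$. They and D. Chen [C] obtained partial results for $r\geq4$.

In this paper we determine, Zariski locally, which schemes arise. Since $\mathrm{Hilb}^p$ is defined over $\mathbb Q$, they must be defined over $\overline{\mathbb Q}$. In Theorem 5.2 we show that there is no other restriction:

> *Let $Z$ be a scheme of finite type defined over $\overline{\mathbb Q}$ and let $z\in Z(\mathbb C)$. Then $z$ has a Zariski neighbourhood $T$ such that $T\cong H/\mathrm{PGl}$ for a connected component $H$ of some $\mathrm{Sm}^p$.*

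In characteristic zero this gives Vakil's theorem with no parameters except those of $\mathrm{PGl}$, and it adds a birational statement. The smallest case, where $Z$ is a point, disproves the two conjectures above (Corollary 5.3). It also follows that the smooth parts of Fumasoli's connected strata can have arbitrarily many connected components, which cohomology does not distinguish (Corollary 5.4). Our $r$ is large and depends on $Z$ (see Question 5.5).

*Sketch of the proof:* Let $B$ be a symmetric curve in an abelian variety $A$, and embed the Kummer variety $X=A/\pm1$ by the even sections of a line bundle $L$. We consider the curves
$$Y=[\ell]^{-1}(B)/\pm1\ \subset\ X\subset\mathbb P^r.$$
For large $\ell$, the schemes $X$ and $Y$ have the same sections in low degrees (Proposition 3.3). Hence every deformation of $Y$ lies on a deformation of $X$. This way of using equations of low degree comes from [FP] and [V]. The difference is that $Y$ is not a complete intersection in $X$. Its normal bundle in $X$ comes from $B$, and it acquires no new sections as $\ell$ grows. So the deformations of $Y$ are those of the triple $(A,B,L)$ (Proposition 3.6).

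Following the idea of von Staudt and N. Mnëv [Mn], we then rewrite the equations of $Z$ as conditions on a configuration. Ours are similarities between triangles with vertices $a_1,\dots,a_m\in\mathbb C$ (Proposition 2.6). We take for $B$ the curve $y_i^2=x-a_i$ ($1\le i\le m$), and for $A$ the dual of one of its Prym varieties. Each triangle gives an elliptic factor of $A$, and each similarity gives an isomorphism between two such factors. One polarization $L$ records all these isomorphisms. The deformations of $(A,B,L)$ are then exactly the solutions of the given equations (Proposition 4.7).

## 2 Preliminaries

We first fix notation and recall the results to be used. Then we translate polynomial equations into similarities of triangles.

### 2.1 Notations and known results

**Convention 2.1.** We work over $\mathbb C$, and points are closed points. A scheme of finite type is *defined over* a subfield if it arises by base change from a scheme of finite type over that subfield. A scheme defined over $\overline{\mathbb Q}$ is open and closed in one defined over $\mathbb Q$, namely in a finite disjoint union of its conjugates.

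By $R$ we denote a local Artinian $\mathbb C$-algebra with residue field $\mathbb C$, and by $R\to R'$ a surjection whose kernel has length one. Lifts are always flat. The eigenspaces of an involution are marked by $+$ and $-$. For an abelian variety $A$ we write $\hat A=\operatorname{Pic}^0A$, and $\lambda_L:A\to\hat A$ is the homomorphism defined by a line bundle $L$.

**Remark 2.2.** We use the following standard facts (cf. [Se], [MFK, Ch. 6], [O]).

A) The lifts from $R'$ to $R$ of a deformation of a closed subscheme $X$ form a torsor under $\operatorname{Hom}(\mathcal I_X,\mathcal O_X)$, if there are any. For smooth schemes the group is $H^1(\mathcal T)$. For line bundles it is $H^1(\mathcal O)$, and the obstruction lies in $H^2(\mathcal O)$.

B) A deformation of an abelian variety with a lift of the origin is an abelian scheme. A pair $(A,L)$ with $L$ ample is unobstructed. A homomorphism lifts in at most one way, and it lifts if a nonzero multiple does. If an endomorphism lifts to two lifts of $A_{R'}$, then it commutes with their difference in
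$$H^1(\mathcal T_A)=\operatorname{Hom}(H^0(\Omega^1_A),H^1(\mathcal O_A)).$$

C) Finite étale covers and their isomorphisms lift uniquely. An isomorphism of smooth projective curves of genus at least two over $R$ is determined by its closed fibre.

**Proposition 2.3.** *Let $M$ be a line bundle and $F$ a vector bundle on a smooth projective curve of genus $g$. The map $H^0(M)\otimes H^0(F)\to H^0(M\otimes F)$ is surjective in each of the following cases.*

a) [B, Theorem 1] *$\deg M\geq2g$, and $F$ is semistable of slope greater than $2g$.*

b) [G, 4.e.1] *$F$ is a base point free line bundle and $h^1(M\otimes F^{-1})\leq h^0(F)-2$.* □

### 2.2 Similarity systems

**Notation 2.4.** The abscissae of the torsion points of $y^2=x^3-x$ are algebraic numbers of bounded height [Si, VIII.9.3]. Hence so are their differences. We fix an integer $\mu\geq4$ such that $\mu-2$ is not one of these differences.

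Let $[m]:=\{1,\dots,m\}$. Define $\mathrm{Conf}_m\subset\mathbb A^m$ by $a_1=0$, $a_2=1$ and $a_i\neq a_j$ for $i\neq j$.

**Definition 2.5.** A *similarity* $s$, written $(a_i,a_j,a_k)\sim(a_{i'},a_{j'},a_{k'})$, is an equation
$$\frac{a_k-a_i}{a_j-a_i}=\frac{a_{k'}-a_{i'}}{a_{j'}-a_{i'}},$$
where $I_s=\{i,j,k\}$ and $I'_s=\{i',j',k'\}$ are different three-element subsets of $[m]$. Its *ratio* is $\rho_s:=(a_{j'}-a_{i'})/(a_j-a_i)$.

A *similarity system* $\mathcal S$ is a finite set of similarities for which the unordered pairs $\{I_s,I'_s\}$ are distinct. It defines a closed subscheme $T(\mathcal S)\subset\mathrm{Conf}_m$. We call $\mathcal S$ *admissible* if

1. $m$ is odd and $m\geq7$,
2. every $\rho_s$ is the square of a regular function on $T(\mathcal S)$,
3. the constants $0,1,\dots,\mu$ occur among the functions $a_i$ on $T(\mathcal S)$.

**Proposition 2.6.** *Let $Z$ be defined over $\mathbb Q$ and let $z\in Z$. There is an admissible system $\mathcal S$ such that $T(\mathcal S)$ is isomorphic, over $\mathbb Q$, to an open neighbourhood of $z$.*

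*Proof.* We may assume that $Z$ is affine. We first present $Z$ by equations of two kinds:

- (L) $\alpha x_i+\beta x_j+\gamma x_k=\delta$, with rational coefficients which may vanish;
- (P) $x_k=x_ix_j$, where $x_i$ is a square on $Z$, $x_i(z)\neq0$ and $x_j(z)\neq0,1$.

Introduce variables for partial sums and products, and use $4xy=(x+y)^2-(x-y)^2$. This reduces us to equations (L) and equations $v=u^2$. Replacing $(u,v)$ by new variables $(u+t,\ v+2tu+t^2)$ for a suitable integer $t$, we may assume $u(z)\neq0,\pm1$. Now introduce variables $u',v',w,w'$ subject to
$$u'=u+1,\quad v'=v+2u+1,\quad w=vu,\quad w'=w+3v+3u+1.$$
Then $v'u'-w'=2(u^2-v)$, so $v=u^2$ may be replaced by $w'=v'u'$. Both products are of kind (P), because $v=u^2$ and $v'=u'^2$ on $Z$. The linear equations split into equations of kind (L).

Next we list polynomials in the $x_i$, which will be the points $a_1,\dots,a_m$, together with similarities among them. The letters $c_i,c,t,u$ denote rational parameters, chosen anew for each item.

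(i) For each variable $x_i$ take the point $x_i+c_i$.

(ii) For each equation (L) take the six points and the similarity
$$(c,\ c+1,\ \alpha x_i+t)\sim(\beta x_j+u,\ \beta x_j+u+1,\ \delta-\gamma x_k+t+u-c).$$

(iii) For each equation (P) take the six points and the similarity
$$(c,\ c+1,\ x_j+c)\sim(t,\ x_i+t,\ x_k+t).$$

(iv) Each non-constant point in (ii) and (iii) equals $f(x_i+c_i)$ for some $i$ and some invertible affine map $f$ over $\mathbb Q$. For this point add four constants and the similarity
$$(c,\ c+1,\ x_i+c_i)\sim(f(c),\ f(c+1),\ f(x_i+c_i)).$$

The difference of two listed points, evaluated at $z$, is a nonzero polynomial in the parameters. In (iii) this uses the conditions in (P). So we may fix the parameters such that all values at $z$ are distinct.

(v) Choose an integer $D$ exceeding the absolute values of all these numbers. Add the constants $b_i=D+i$ for $0\leq i\leq e$, where $e\geq\max\{\mu,6\}$. Impose
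$$(b_i,b_{i+1},b_{i+2})\sim(b_{i+1},b_{i+2},b_{i+3})\quad(0\le i\le e-3),\qquad (b_2,b_3,b_4)\sim(b_2,b_1,b_0).$$
For each constant $c$ listed earlier, impose that $(b_0,b_1,c)$ be similar to a triple of the $b_i$ which has the same shape. Such a triple exists for large $e$, since $c$ is rational. Choose $e$ such that the total number $m$ of points is odd.

Translate all points by $-D$, and number them so that $b_0,b_1$ come first. By construction the pairs $\{I_s,I'_s\}$ are distinct.

Now regard the points as unknowns. The first similarities of (v) say that $q=(b_{i+2}-b_{i+1})/(b_{i+1}-b_i)$ is independent of $i$, and the next one gives $q^2=1$. As $b_2-b_0$ is a unit, so is $q+1$, whence $q=1$. Therefore (v) forces all constants to have their prescribed values.

Then (iv) expresses every non-constant point through those of (i), and (ii), (iii) become the equations (L), (P). These deductions hold over any $\mathbb Q$-algebra. Hence $T(\mathcal S)$ is the open subscheme of $Z$ on which the listed points are distinct. The ratios in (iii) are the squares $x_i$, and all other ratios are constants. □

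## 3 Curves on Kummer varieties

In this section we attach projective curves to a curve in a polarized abelian variety. We show that they determine this datum (Lemma 3.5) and have no further deformations (Proposition 3.6).

### 3.1 Symmetric triples

**Definition 3.1.** A *symmetric triple* $(A,B,L)$ consists of

- an abelian variety $A$ of dimension $n\geq3$,
- a smooth connected closed curve $B\subset A$ with $-B=B$ and $0\notin B$,
- the pull-back $L$ of a very ample line bundle $\mathcal O_X(1)$ on $X:=A/\pm1$.

The triple is *good* if

1. the restriction $\hat A\to\operatorname{Pic}^0B$ is injective,
2. $H^0(\mathcal N_{B/A}\otimes\eta)=0$ for every nontrivial torsion point $\eta\in\hat A$,
3. $H^0(\mathcal N_{B/A})^+=0$.

Families and deformations of triples are defined in the same way, using abelian schemes. The action of $-1$ on $L$ is part of the data.

**Notation and Remark 3.2.** Let $(A,B,L)$ be good. A basis of $H^0(L)^+$ embeds $X$ in a space $\mathbb P^r$. For an even integer $\ell>0$ set
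$$C:=[\ell]^{-1}(B)\subset A,\qquad Y:=C/\pm1\subset X\subset\mathbb P^r.$$
Since $0\notin B$, the curve $C$ does not meet $A[2]$. Thus both $C\to B$ and $C\to Y$ are étale. We have
$$\mathcal N_{C/A}=[\ell]^*\mathcal N_{B/A},\qquad [\ell]_*\mathcal O_C=\bigoplus_{\eta\in\hat A[\ell]}\eta|_B.$$
So $C$ is connected by condition 1, and conditions 2 and 3 give
$$H^0(\mathcal N_{C/A})^+=0.\tag{1}$$
The smooth curve $Y$ satisfies $2g(Y)-2=\ell^{2n}(g(B)-1)$. In families, $X$ and $Y$ are flat and their formation commutes with base change.

The next proof combines the Fourier–Mukai transform with Serre vanishing, as C. Hacon did in [Ha]. Related asymptotics under $[\ell]$ are studied by Z. Jiang and G. Pareschi [JP].

**Proposition 3.3.** *Let $k\geq1$. For all sufficiently large even $\ell$ the restriction*
$$H^0(\mathcal O_X(k))\to H^0(\mathcal O_Y(k))$$
*is bijective. In a family of good triples over a scheme of finite type, the bound on $\ell$ can be chosen uniformly.*

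*Proof.* Replace $L$ by $L^k$. It suffices to prove $H^i(\mathcal I_C\otimes L)=0$ for $i=0,1$, and then to take invariants under $-1$.

Let $\mathbf F$ and $\hat{\mathbf F}$ be the Fourier–Mukai transforms from $A$ to $\hat A$ and back. By [Mk, 2.2, 3.4, 3.11] there is a vector bundle $W$ on $\hat A$ such that
$$[\ell]_*L=\hat{\mathbf F}([\ell]^*W)[n],\qquad \lambda_L^*W^\vee\cong L^{\oplus h^0(L)}.$$
As $\mathcal I_C=[\ell]^*\mathcal I_B$, the projection formula and Serre duality give
$$H^i(\mathcal I_C\otimes L)\cong\mathbb H^{n+i}\big(\mathbf F(\mathcal I_B)\otimes[\ell]^*W\big)\cong\mathbb H^{-i}\big(\mathbf F(\mathcal I_B)^\vee\otimes[\ell]^*W^\vee\big)^*,\tag{2}$$
where $\vee$ denotes the derived dual.

Consider the triangle
$$\mathbf F(\mathcal O_B)^\vee\to\mathbf F(\mathcal O_A)^\vee\to\mathbf F(\mathcal I_B)^\vee.$$
The middle term is the skyscraper sheaf $\mathbb C_0$ in degree zero. The first term has cohomology sheaves $\mathcal G$ in degree $-1$ and $\mathcal Q$ in degree $0$, and no others.

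The fibre of $\mathcal Q$ at $\eta$ is $H^0(\eta|_B)^*$. By condition 1, $\mathcal Q=\mathcal O_\Delta$ for a finite scheme $\Delta$ supported at $0$. By cohomology and base change, the section $1$ of $\mathcal O_B$ extends to a section of the Poincaré bundle on $B\times\Delta$, and this section trivializes it. So $\Delta$ lies in the kernel of $\hat A\to\operatorname{Pic}^0B$, which is a reduced point.

The map $\mathcal Q\to\mathbb C_0$ is dual to $H^0(\mathcal O_A)\to H^0(\mathcal O_B)$, hence an isomorphism. It follows that $\mathbf F(\mathcal I_B)^\vee=\mathcal G[2]$. By (2), the dual of $H^i(\mathcal I_C\otimes L)$ is $H^{2-i}(\mathcal G\otimes[\ell]^*W^\vee)$. This is a direct summand of
$$H^{2-i}\big(A,\lambda_L^*\mathcal G\otimes L^{\ell^2}\big)^{\oplus h^0(L)},$$
which vanishes for $i=0,1$ and $\ell\gg0$.

In a family, $\mathbf F(\mathcal I_B)^\vee$ is a perfect complex which commutes with base change. So the sheaves $\mathcal G$ are the fibres of one flat coherent sheaf, and Serre's bound is uniform. □

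**Definition and Remark 3.4.** Given a family of good triples over a scheme of finite type, fix $k_1,k_2\geq1$ such that each member has a presentation
$$\bigoplus\mathcal O_{\mathbb P^r}(-k_2)\to\bigoplus\mathcal O_{\mathbb P^r}(-k_1)\to\mathcal I_X\to0.$$
We call an even $\ell$ *large* if the restriction in Proposition 3.3 is bijective for $k=1,k_1,k_2$ and for all members. Then:

A) $Y$ is nondegenerate and $h^0(\mathcal O_Y(1))=r+1$.

B) $X$ is cut out by the forms of degree $k_1$ which vanish on $Y$.

C) The map $\operatorname{Hom}(\mathcal I_X,\mathcal O_X)\to\operatorname{Hom}(\mathcal I_X,\mathcal O_Y)$ is bijective. Indeed, the presentation exhibits both spaces as the kernel of the same map.

### 3.2 Isomorphisms and deformations

**Lemma 3.5.** *Let $\ell$ be large for two good triples $(A,B,L)$ and $(A',B',L')$, with the same $k_1$. Every projectivity carrying $Y$ to $Y'$ is induced by an isomorphism of varieties $u:A\to A'$ with $u(C)=C'$. The linear part $u_0$ of $u$ preserves the polarizations, and it satisfies $[\ell]\circ u=u_0\circ[\ell]$ and $u_0(B)=B'$.*

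*Proof.* By 3.4 B) the projectivity carries $X$ to $X'$. The smooth locus of $X$ has fundamental group $\pi_1(A)\rtimes\{\pm1\}$. The subgroup $\pi_1(A)$ consists of the elements which do not have order two, so it is preserved by isomorphisms.

Hence the projectivity lifts to $A\setminus A[2]\to A'\setminus A'[2]$, and this map extends to an isomorphism $u$ with $u^*L'\cong L$. As $u$ commutes with $-1$, the point $u(0)$ is killed by $2$, and so by $\ell$. The assertions follow. □

**Proposition 3.6.** *Let $\ell$ be large. Let $Y_{R'}\subset\mathbb P^r_{R'}$ be attached to a deformation $(A_{R'},B_{R'},L_{R'})$ of a good triple and to a basis of $H^0(L_{R'})^+$. Then every lift $Y_R\subset\mathbb P^r_R$ of $Y_{R'}$ is attached to a lift of these data.*

*Proof.* *Step 1: $Y_R$ lies on a lift of $X_{R'}$.* By 2.2 B) the pair $(A_{R'},L_{R'})$ lifts to $R$. The lifts of the line bundle form an affine space on which $-1$ has a fixed point, so the lift can be chosen equivariantly. The basis lifts since $H^1(L)=0$. We obtain a lift $X_R\subset\mathbb P^r_R$ of $X_{R'}$.

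The map $\mathcal I_{X_R}\to\mathcal O_{Y_R}$ vanishes over $R'$. So it is given by an element of $\operatorname{Hom}(\mathcal I_X,\mathcal O_Y)$. Changing $X_R$ by $\psi\in\operatorname{Hom}(\mathcal I_X,\mathcal O_X)$ changes this element by the restriction of $\psi$. By 3.4 C) we may therefore replace $X_R$ by a lift which contains $Y_R$.

*Step 2: This lift comes from an abelian scheme.* Let $U:=A\setminus A[2]$. The étale double cover $U$ of the smooth locus of $X$ lifts to a cover $U_R$ of the corresponding open part of $X_R$. It carries an involution, the pull-back of $\mathcal O(1)$, and $r+1$ invariant sections.

Since $n\geq3$, the map $H^i(\mathcal O_A)\to H^i(\mathcal O_U)$ is bijective for $i\le1$ and injective for $i=2$. Also $\mathcal T_A$ is trivial. By 2.2 A), $U_R$ extends to a lift $A_R$ of $A_{R'}$, and the line bundle extends to a lift $L_R$. As $\mathcal O_{A_R}$ is the direct image of $\mathcal O_{U_R}$, the involution and the sections extend too.

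The fixed scheme of the involution is étale over $R$. Take its section through $0$ as origin. By 2.2 B), $A_R$ is an abelian scheme and the involution is $-1$.

*Step 3: The curve descends.* The preimage $C_R\subset U_R$ of $Y_R$ is a lift of $C_{R'}$ which is stable under $-1$. All lifts of $C_{R'}$ in $A_R$ form an affine space under $H^0(\mathcal N_{C/A})$. The finite group $A[\ell]\rtimes\{\pm1\}$ acts on this space by affine maps, so it has a fixed point.

By (1), $C_R$ is the only fixed point of $-1$. Hence $C_R$ is stable under $A[\ell]$. Thus $C_R=[\ell]^{-1}(B_R)$ for a symmetric lift $B_R$ of $B_{R'}$. □

## 4 Humbert curves

Throughout this section $\mathcal S$ is an admissible similarity system and $T$ is a connected component of $T(\mathcal S)$. We construct a family of good triples over $T$. We then show that it contains all deformations of its members (Proposition 4.7). The curves we use are the classical generalized Humbert curves (cf. [GHL]).

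### 4.1 The embedding in an abelian variety

**Notation and Remark 4.1.** A) For $a\in\mathrm{Conf}_m$ let $B\subset\mathbb P^m$ be defined by
$$y_i^2-y_j^2=(a_j-a_i)y_0^2\qquad(1\le i<j\le m).$$
It is a smooth complete intersection of $m-1$ quadrics. On the chart $y_0=1$ we have $y_i^2=x-a_i$ for a function $x$.

The map $x:B\to\mathbb P^1$ is Galois. Its group $G=(\mathbb Z/2)^m$ is generated by the sign changes $\sigma_i$ of the $y_i$. It is branched over $a_1,\dots,a_m,\infty$, with inertia groups generated by $\sigma_1,\dots,\sigma_m$ and $\iota:=\sigma_1\cdots\sigma_m$. Over $a_i$, both $y_i$ and $dx$ have order one. Over $\infty$, the orders of $x$, $y_i$, $dx$ are $-2,-1,-3$.

B) The double cover $\pi:B\to B_0:=B/\iota$ has $2^{m-1}$ ramification points. So $\pi_*\mathcal O_B=\mathcal O\oplus\delta^{-1}$ with $\deg\delta=2^{m-2}\geq32$. The curve $B_0$ is a complete intersection of $m-2$ quadrics in $\mathbb P^{m-1}$. The canonical bundles of $B$ and $B_0$ are therefore very ample, so both curves are non-hyperelliptic of genus at least three.

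C) Let $\mathcal J$ be the set of subsets $I\subset[m]$ with $\#I$ odd and $\#I\geq3$. For $I\in\mathcal J$, the function $y_I:=\prod_{i\in I}y_i$ defines a map of degree $2^{m-1}$ from $B$ to the curve
$$D_I:\ y^2=\prod_{i\in I}(x-a_i).$$
Decomposing under $G$, we get
$$V:=H^0(\omega_B)^-=\bigoplus_{I\in\mathcal J}V_I,\qquad V_I=\Big\{h(x)\frac{dx}{y_I}\ \Big|\ \deg h\leq\frac{\#I-3}2\Big\}.$$
The base locus of $V_I$ is the set $x^{-1}\{a_i\mid i\notin I\}$.

**Lemma 4.2.** *Let $S\subset[m]$ have even cardinality. Let $H^0(\omega_B^2)_S$ be the subspace on which $G$ acts as on $y_S$. There are $I,I'\in\mathcal J$ with symmetric difference $S$ and $\#I\geq5$ such that*
$$V_I\cdot V_{I'}=H^0(\omega_B^2)_S.$$
*In particular $V\cdot V=H^0(\omega_B^2)^+$.*

*Proof.* If $\#S\leq m-3$, take $I=[m]$ and $I'=[m]\setminus S$. If $\#S=m-1$, choose a two-element set $S'\subset S$, and take $I=[m]\setminus S'$ and $I'=([m]\setminus S)\cup S'$. In both cases $I\cup I'=[m]$.

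The elements of $H^0(\omega_B^2)_S$ have the form $h(x)\,dx^2/(y_Iy_{I'})$ with $h$ rational. The second factor has order $0$ or $1$ over each $a_i$, order $\#I+\#I'-6$ over $\infty$, and order $0$ elsewhere. So regularity means that $h$ is a polynomial of degree at most $(\#I+\#I'-6)/2$. These elements form the space $V_I\cdot V_{I'}$. □

Set $A:=J(B)/\pi^*J(B_0)$. Then $H^0(\Omega^1_A)=V$, and $\hat A$ is the Prym variety, that is, the identity component of the kernel of the norm $J(B)\to J(B_0)$. Fix three of the points $(0:\pm1:\dots:\pm1)$, say $o,o_1,o_2$, and define
$$\alpha:B\to A,\qquad b\mapsto[b+o-o_1-o_2].$$
This makes sense in the family over $\mathrm{Conf}_m$. We have $\alpha\circ\iota=-\alpha$.

**Lemma 4.3.** *The map $\alpha$ is a closed immersion and $0\notin\alpha(B)$.*

*Proof.* Suppose that a divisor $D$ supported on the fixed points of $\iota$ is linearly equivalent to some $\pi^*D_0$. A function with divisor $D-\pi^*D_0$ is even or odd under $\iota$. So the multiplicities of $D$ at all $2^{m-1}$ fixed points have the same parity.

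Let $\alpha(b)=\alpha(b')$ with $b\neq b'$. The class of $b-b'$ is invariant under $\iota$, so $b+\iota b'\sim b'+\iota b$. As $B$ is not hyperelliptic, $b$ and $b'$ are fixed points. This contradicts the observation above.

If $\alpha(b)=0$, then $b\sim\iota b$, so $b$ is a fixed point. The divisor $b+o-o_1-o_2$ has two or four odd multiplicities, which is again impossible.

Finally, $\alpha$ is unramified because $V_{[m]}$ has no base points. □

From now on we identify $B$ with $\alpha(B)$.

**Proposition 4.4.** *For every $a\in T$, the curve $B\subset A$ satisfies conditions 1–3 of Definition 3.1.*

*Proof.* Condition 1 holds because $J(B)\to A$ has connected kernel. Consider the sequence
$$0\to\mathcal T_B\to V^*\otimes\mathcal O_B\to\mathcal N_{B/A}\to0.$$
As $V^+=0$, it shows that $H^0(\mathcal N_{B/A})^+$ is dual to the cokernel of $V\otimes V\to H^0(\omega_B^2)^+$. So condition 3 follows from Lemma 4.2.

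Let $\eta\in\hat A$ be nontrivial with $H^0(\mathcal N_{B/A}\otimes\eta^{-1})\neq0$. We must show that $\eta$ is not torsion. By the same sequence, the map
$$V\otimes H^0(\omega_B\otimes\eta)\to H^0(\omega_B^2\otimes\eta)$$
is not surjective. Put
$$M:=\omega_{B_0}\otimes\delta,\qquad F:=\pi_*(\omega_B\otimes\eta),\qquad g_0:=g(B_0).$$
Then $\omega_B=\pi^*M$ and $V=H^0(M)$. So our map is $H^0(M)\otimes H^0(F)\to H^0(M\otimes F)$. Both $\deg M$ and the slope $2g_0-2+\frac12\deg\delta$ of $F$ exceed $2g_0$.

By Proposition 2.3 a), the rank two bundle $F$ is unstable. Hence there is an exact sequence
$$0\to F_1\to F\to F_2\to0$$
with line bundles $F_1,F_2$ and $\deg F_1>2g_0$. Multiplication by $H^0(M)$ is surjective for $F_1$, and $H^1(F_1)=0$. So it is not surjective for $F_2$.

Write $F_2=\omega_{B_0}\otimes\xi$. Duality for $\pi$ gives
$$H^0(\pi^*\xi\otimes\eta^{-1})=\operatorname{Hom}(F,F_2)\neq0.\tag{3}$$
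Therefore $\deg\xi\geq0$ and $\xi\neq\mathcal O$. By Riemann–Roch,
$$h^1(M\otimes F_2^{-1})-h^0(F_2)=h^0(\delta\otimes\xi^{-1})-\deg\delta.$$
By Clifford's theorem and Riemann–Roch,
$$h^0(\delta\otimes\xi^{-1})\leq\max\{\tfrac12\deg\delta+1,\ \deg\delta+1-g_0\}\leq\deg\delta-2.$$
So Proposition 2.3 b) shows that $F_2$ has a base point $\pi(b)$. This means $H^0(\xi^{-1}(\pi(b)))\neq0$. Together with (3) it gives
$$\eta=\mathcal O_B(b+\iota b-D)$$
with $D$ effective of degree two.

The norm of $\eta$ is trivial and $B_0$ is not hyperelliptic, so $\pi_*D=2\pi(b)$. Since $\eta$ is nontrivial, we get $b\neq\iota b$ and $\eta^{\pm1}=\mathcal O_B(b-\iota b)$.

Assume that $\eta$ is torsion. For $\#I=3$ the involution $\iota$ induces $-1$ on the elliptic curve $D_I$. So the image of $b$ in $D_I$ is a torsion point. Apply this to the triples of constants $0,1,2$ and $\mu-2,\mu-1,\mu$. Then $x(b)-1$ and $x(b)-\mu+1$ are both abscissae of torsion points of $y^2=x^3-x$. They differ by $\mu-2$, contrary to Notation 2.4. □

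### 4.2 The polarization of a similarity system

**Notation and Remark 4.5.** A) The norm maps induce a homomorphism
$$\nu:A\to J:=\prod_{I\in\mathcal J}J(D_I),$$
which is an isogeny by 4.1 C). We use it to identify endomorphisms of $A$ and of $J$ with rational coefficients. The projector $e_I$ onto $J(D_I)$ lies in the image of $\mathbb Q[G]$.

B) For each $s\in\mathcal S$ choose a square root of $\rho_s$ on $T$. The affine map between the two triangles of $s$, together with $y\mapsto\rho_s^{3/2}y$, is an isomorphism of elliptic curves
$$f_s:D_{I_s}\to D_{I'_s}$$
over $T$. We regard $f_s$ and $f_s^{-1}$ as endomorphisms of $J$ which vanish on the other factors.

Fix an integer $n_0>\#\mathcal S$. Put $n_I:=n_0$ for $\#I=3$, and choose distinct integers $n_I>2n_0$ for $\#I\geq5$. Define
$$\theta:=\sum_{I\in\mathcal J}n_Ie_I+\sum_{s\in\mathcal S}(f_s+f_s^{-1}).$$
This endomorphism is symmetric for the product principal polarization of $J$. Each $f_s+f_s^{-1}$ has operator norm one, so the eigenvalues of $\theta$ on the elliptic factors lie in $(0,2n_0)$. Thus $\theta$ is positive, and for $\#I\geq5$ the space $V_I$ is its full eigenspace for the eigenvalue $n_I$.

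C) The pull-back of the Poincaré bundle by $(1,\theta):J\to J\times\hat J$ is relatively ample and defines the polarization $2\theta$. Let $L_0$ be its pull-back to $A$. The bundle $L_0\otimes(-1)^*L_0$ descends to a relatively ample bundle on $A/\pm1$. Let $L$ be a power for which the descended bundle is relatively very ample. By Proposition 4.4, $(A,B,L)$ is a family of good triples over $T$.

D) Every triple, and every deformation of a triple, carries Matsusaka's endomorphism
$$\varphi:A\xrightarrow{\lambda_L}\hat A\to J(B)\to A.$$
The composition $J(D_I)\to J(B)\to J(D_{I'})$ is $2^{m-1}$ for $I=I'$ and zero otherwise. So in our family $\varphi$ is a fixed nonzero multiple of $\theta$.

**Lemma 4.6.** *Let $a,a'\in T(\mathcal S)$. Form their triples with the same integers, but with any choice of the square roots. Let $u_0:A\to A'$ be an isomorphism of polarized abelian varieties with $u_0(B)=B'$. Then $a=a'$ and $u_0|_B\in G$.*

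*Proof.* The map $u_0$ intertwines $\varphi$ and $\varphi'$. Hence it identifies the spaces $V_I$ of the two curves whenever $\#I\geq5$.

The linear system $V_{[m]}$ defines the map $x$ followed by a Veronese embedding. So $u_0|_B$ covers a projectivity $\tau$ of $\mathbb P^1$. The base loci of the $V_I$ with $\#I=m-2$ show that $\tau\{a_i,a_j\}=\{a'_i,a'_j\}$ for all $i\neq j$. Thus $\tau(a_i)=a'_i$ for all $i$. Since $\tau$ fixes $0,1,2$, it is the identity. □

**Proposition 4.7.** *Let $a'\in T(R')$. Every lift $(A_R,B_R,L_R)$ of the triple of $a'$ is isomorphic to the triple of a lift $a\in T(R)$ of $a'$.*

*Proof.* The involution $-1$ restricts to a lift of $\iota$ on $B_R$. The Albanese homomorphism $J(B_R)\to A_R$ kills $\pi^*J(B_R/\iota)$. It identifies the quotient with $A_R$, because it does so on the closed fibre. The embedding $B_R\subset A_R$ is determined by its closed fibre and by this homomorphism, because it is symmetric and $A_R[2]$ is étale. So $(A_R,B_R)$ is determined by $(B_R,\iota)$.

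Choose any lift $a\in\mathrm{Conf}_m(R)$ of $a'$. It gives a second lift $B_a\subset A_a$, on which $G$ acts. The lifts $B_R$ and $B_a$ differ by a class
$$\zeta\in H^1(\mathcal T_B)^+=\big(H^0(\omega_B^2)^+\big)^*.$$
The lifts $A_R$ and $A_a$ then differ by the cup product with $\zeta$, a map $V\to H^1(\mathcal O_B)^-$.

Let $\#I\geq5$. Then $e_I$ is a polynomial in $\varphi$ with rational coefficients, so a multiple of $e_I$ lifts to $A_R$. A multiple also lifts to $A_a$, since $e_I$ comes from $\mathbb Q[G]$. By 2.2 B), the cup product with $\zeta$ commutes with $e_I$. Hence
$$\zeta(V_I\cdot V_{I'})=0\qquad\text{for all }I'\neq I.$$
By Lemma 4.2, $\zeta$ vanishes on $H^0(\omega_B^2)_S$ for all $S\neq\emptyset$. So $\zeta$ lies in
$$H^1(\mathcal T_B)^G=H^1\big(\mathbb P^1,\mathcal T_{\mathbb P^1}(-a_1-\dots-a_m-\infty)\big).$$
This is the space of first order motions of the branch points. After changing the lift $a$, we may therefore assume that $(A_R,B_R)=(A_a,B_a)$.

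Now multiples of all the $e_I$ lift to $A_R$, and so does $\varphi$. Since the pairs $\{I_s,I'_s\}$ are distinct, we have $e_{I'_s}\theta e_{I_s}=f_s$. So each $f_s$ lifts to an isomorphism of elliptic curves over $R$. This isomorphism induces an affine map of the $x$-line which matches the points of order two in the prescribed order. Hence the similarity $s$ holds for $a$, and $a\in T(R)$.

Finally, two symmetric lifts of $L_{R'}$ differ by an element of $H^1(\mathcal O_A)^+=0$, and the action of $-1$ lifts uniquely. □

## 5 Connected components and cohomological strata

It remains to assemble the curves of Section 3 into a family over $T$, and to show that this family fills a connected component.

### 5.1 The main theorem

**Notation 5.1.** Let $T$ and $(A,B,L)$ be as in 4.5, and let $\ell$ be large. The spaces $H^0(L)^+$ form a vector bundle on $T$, of rank $r+1$ say. Let $P\to T$ be the Zariski locally trivial $\mathrm{PGl}$-torsor of its bases up to scalars. The curves $Y$ define an equivariant morphism
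$$\Psi:P\to\mathrm{Sm}^p.$$
Here $p$ depends on $\ell$, but $r$ does not.

**Theorem 5.2.** *Let $Z$ be a scheme of finite type defined over $\overline{\mathbb Q}$ and let $z\in Z(\mathbb C)$. There are an open neighbourhood $T$ of $z$, an integer $r$, and Hilbert polynomials $p$ of curves of arbitrarily large genus in $\mathbb P^r$, with the following property.*

*The scheme $\mathrm{Sm}^p$ has a connected component $H$ which admits a smooth surjective $\mathrm{PGl}$-invariant morphism*
$$q:H\to T$$
*whose fibres are the $\mathrm{PGl}$-orbits. More precisely, there is a $\mathrm{PGl}$-torsor over $T$ with a surjective étale equivariant $T$-morphism to $H$.*

*Proof.* By 2.1 and 2.6 we may take for $T$ a connected component of $T(\mathcal S)$, with $\mathcal S$ admissible. We use Notation 5.1. By 3.2 the genus of $Y$ tends to infinity with $\ell$.

*Step 1: Two $R$-points of $P$ with the same image under $\Psi$ have the same image in $T$. If their closed points agree, they are equal.*

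Let $a,a'\in T(R)$ be their images. The curves $Y_a$ and $Y_{a'}$ are projectively equivalent over $R$. By Lemmata 3.5 and 4.6, the closed points of $a$ and $a'$ agree. Moreover, on the closed fibre the equivalence lifts to an automorphism of $C$ which covers an element of $G\subset\operatorname{Aut}B$.

By 2.2 C) this automorphism lifts to an isomorphism $C_a\to C_{a'}$ which normalizes $A[\ell]$. That isomorphism descends to $B_a\to B_{a'}$, and the descended map commutes with $G$. So it induces a projectivity of $\mathbb P^1_R$ which sends each $a_i$ to $a'_i$. This projectivity fixes $0,1,2$, whence $a=a'$.

If the closed points in $P$ agree, the two bases differ by an element of $\mathrm{PGl}(R)$ which reduces to the identity and preserves $Y_a$. By 2.2 C) it acts trivially on $Y_a$. As $Y_a$ contains $r+2$ sections in general position, it is the identity.

*Step 2: $\Psi$ is étale.*

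Fix a point of $P$, with image $Y$. By Propositions 3.6 and 4.7 and induction on the length of $R$, every deformation of $Y$ in $\mathbb P^r_R$ comes from an $R$-point of $P$ centred at the fixed point. By Step 1 this $R$-point is unique. So $\Psi$ induces isomorphisms of completed local rings.

Let $H$ be the image of $\Psi$. It is an open connected subscheme of $\mathrm{Sm}^p$. By Step 1 the two morphisms $P\times_HP\to T$ agree on all Artinian points, so they are equal. By étale descent, $P\to T$ factors through a morphism $q:H\to T$. It is smooth, surjective and invariant, and its fibres are the orbits.

*Step 3: $H$ is closed in $\mathrm{Sm}^p$.*

Let $\mathcal Y$ be a point of $\mathrm{Sm}^p$ with values in $\mathbb C[[t]]$ whose generic point lies in $H$. We may replace $t$ by a root of $t$ whenever necessary. Then the generic point lifts to $P$ and gives a point $a\in T(\mathbb C((t)))$.

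The curve $Y_a$ has the smooth model $\mathcal Y$. So its étale cover $C_a$ has a smooth model too. The action of $A[\ell]$ extends to this model, and the quotient is a smooth model $\mathcal B$ of $B_a$. The action of $G$ extends to $\mathcal B$ and is faithful on the closed fibre.

Stabilizers of points of a smooth curve are cyclic. Hence the fixed schemes of $\sigma_1,\dots,\sigma_m,\iota$ in $\mathcal B$ are disjoint. They are stable under $G$, so their images in $\mathcal B/G\cong\mathbb P^1_{\mathbb C[[t]]}$ are disjoint as well. This means that $a\in\mathrm{Conf}_m(\mathbb C[[t]])$. Since $T$ is closed in $\mathrm{Conf}_m$, we get $a\in T(\mathbb C[[t]])$.

Our construction now gives a second smooth model of $Y_a$. It is isomorphic to $\mathcal Y$, because the genus is at least two. The two bundles $\mathcal O(1)$ agree on the generic fibre, hence everywhere. The closed fibre $\mathcal Y_0$ is nondegenerate, and $h^0(\mathcal O_{\mathcal Y_0}(1))=r+1$ by 3.4 A). So $\mathcal Y_0$ is projectively equivalent to $Y_{a(0)}$, and it lies in $H$. □

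### 5.2 Consequences

**Corollary 5.3.** a) *For $Z$ and $z$ as in Theorem 5.2 there is a curve $Y\in\mathrm{Sm}^p$ in some $\mathbb P^r$, with finite stabilizer in $\mathrm{PGl}$, such that*
$$\widehat{\mathcal O}_{\mathrm{Hilb}^p,Y}\cong\widehat{\mathcal O}_{Z,z}[[t_1,\dots,t_d]],\qquad d=\dim\mathrm{PGl}.$$

b) *Every irreducible variety $Z$ defined over $\overline{\mathbb Q}$ is birational to $H/\mathrm{PGl}$ for a smooth connected component $H$ of some $\mathrm{Sm}^p$. The image of $H$ in $M_g$ has dimension $\dim Z$.*

c) *Some $\mathbb P^r$ contains rigid smooth connected nondegenerate curves $Y$ of arbitrarily large genus, with $h^0(\mathcal N_{Y/\mathbb P^r})=\dim\mathrm{PGl}$.*

*Proof.* Part a) holds because $\Psi$ is étale. For b), apply the theorem to the smooth locus of $Z$. The map $T\to M_g$ has finite fibres. Indeed, $Y$ has finitely many étale double covers $C$, each $C$ has finitely many Galois quotients $B$, and each $B$ carries finitely many actions of $G$. For c), let $Z$ be a reduced point. □

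**Corollary 5.4.** a) *For every irreducible variety $Z$ defined over $\overline{\mathbb Q}$, some $H^{=}(Y)\cap\mathrm{Sm}^p$ has a connected component whose quotient by $\mathrm{PGl}$ is birational to $Z$.*

b) *For every $k$ there is a curve $Y$ such that $H^{\geq}(Y)\cap\mathrm{Sm}^p$ has at least $k$ connected components which are single orbits and lie in $H^{=}(Y)$.*

*Proof.* a) Take $H$ as in 5.3 b) and a general point $Y\in H$. On $H$ the Hilbert function and the cohomology can vary in only finitely many degrees. By semicontinuity, $H\cap H^{=}(Y)$ is a dense open invariant subset of $H$. It is irreducible, and it is open and closed in $H^{=}(Y)\cap\mathrm{Sm}^p$.

b) Take $Z=\operatorname{Spec}\mathbb C[x]/(x^k-2)$. Then $T(\mathcal S)$ consists of $k$ points, conjugate over $\mathbb Q$. Let $Y$ be the curve attached to one of them, say $a$.

For $\gamma\in\operatorname{Aut}\mathbb C$, the conjugate $Y^\gamma$ lies in $H^{=}(Y)$, and its orbit is a connected component of $\mathrm{Sm}^p$. It is the curve attached to $a^\gamma$ with the conjugate square roots. By Lemmata 3.5 and 4.6, different points $a^\gamma$ give different orbits. □

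**Question 5.5.** The dimension of $A$ grows exponentially with $m$, so our $r$ is very large and depends on $Z$. Can $r$ be chosen independently of $Z$ in Theorem 5.2? By [KKL] the value $r=3$ is impossible already when $Z$ is a point. The method of this paper does not decide whether $r=4$ is always possible.
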